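\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{examples}[theorem]{Examples}
\newtheorem{question}[theorem]{Question}

\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Fit}{\operatorname{F}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}

\begin{document}
\title{Compact Groups Determined by their Group Law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every abstract isomorphism between compact groups is continuous modulo a closed normal pronilpotent subgroup. In particular the group law of a profinite group, prosolvable or not and of any rank, determines its quotient by the Fitting subgroup as a topological group. In general no smaller subgroup will do. It follows that a number field is determined by the abstract Galois group of its maximal four-step solvable extension.
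\end{abstract}

\maketitle

\section{Introduction}

How much of the topology of a compact group can be read off from its multiplication? For connected groups this is well understood. Van der Waerden \cite{vdW} proved that every homomorphism from a compact semisimple Lie group to a compact group is continuous, and Stewart \cite{Stewart} showed that a compact connected group with totally disconnected centre has only one compact group topology. The circle group has discontinuous automorphisms, so the centre is a real obstruction. For Banach algebras the corresponding question has a general answer, due to Johnson \cite{Johnson}: isomorphisms are continuous modulo the Jacobson radical.

For profinite groups the main known results assume finite generation. Every subgroup of finite index in a topologically finitely generated profinite group is open. This was proved by Serre for pro-$p$ groups, by Segal \cite{Segal} for prosolvable groups, and by Nikolov and Segal \cite{NS} in general, using the classification of finite simple groups. Such a group therefore has only one profinite topology. Gartside and Peji\'c \cite{GP} showed that it also has only one Polish topology.

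Without finite generation the topology can fail to be unique. Kiehlmann \cite{Kiehlmann} classified the countably based abelian profinite groups up to abstract isomorphism; for instance, $\prod_n \ZZ/p^n$ and $\ZZ_p\times\prod_n \ZZ/p^n$ are abstractly isomorphic. Bar-On and Nikolov \cite{BN} took up the general problem of when a profinite topology is unique, and found counterexamples which are perfect groups. The method of the finitely generated case is not available for this problem: a group with an infinite elementary abelian quotient has subgroups of finite index that are not open. This applies to free prosolvable groups of infinite rank, and to the Galois groups which occur in the theorems of Neukirch and Uchida \cite{Uchida}. To our knowledge, no published result decides whether the topology of these groups is unique.

We start from Sylow subgroups instead of subgroups of finite index. They are closed, and they can be described without reference to the topology. Although they usually have infinite index, two of them often meet in a subgroup which is open in both. These intersections give the continuity of an isomorphism on each Sylow subgroup, up to the part common to all of them, and continuity then spreads to the whole group. Call a compact group \emph{pronilpotent} if all its Lie quotients are nilpotent, and write $\Fit(G)$ for the Fitting subgroup of a profinite group $G$. We prove the following analogue of Johnson's theorem.

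\begin{theorem*}[\ref{thm_profinite} and \ref{thm_compact}]
Let $\alpha: G\to H$ be an isomorphism between the underlying groups of two compact groups.
\begin{enumerate}
\item There is a closed normal pronilpotent subgroup $S$ of $H$ such that the composite $G\to H/S$ is continuous.
\item If $G$ and $H$ are profinite, then $\alpha$ induces an isomorphism of topological groups $G/\Fit(G)\to H/\Fit(H)$.
\end{enumerate}
In particular, a compact group without nontrivial closed normal pronilpotent subgroups has exactly one compact group topology.
\end{theorem*}

The proof uses neither the classification of finite simple groups nor the theorem of Nikolov and Segal. The result is sharp: a free pro-$p$ group of infinite rank has no nontrivial solvable normal subgroup, and yet there is no proper closed normal subgroup modulo which all its automorphisms are continuous (example \ref{ex_freeprop}). The theorem settles the uniqueness problem for all free pro-$\mathcal C$ groups of infinite rank, with $\mathcal C$ closed under subgroups, quotients and extensions, and for all just infinite profinite groups. It also removes the topology from Uchida's theorem on solvably closed extensions (corollary \ref{cor_galois}). Locally compact and Polish topologies are treated in theorem \ref{thm_other}. We do not classify the groups which have a unique topology in spite of a nontrivial Fitting subgroup.

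In what follows, topological groups are Hausdorff, and homomorphisms, isomorphisms and subgroups are abstract unless stated otherwise. We write $x^h=h^{-1}xh$.

\section{Sylow Subgroups and Homomorphisms}

\begin{definition}
Let $G$ be a profinite group and $\pi$ a set of primes. An element of $G$ is a \emph{$\pi$-element} if, in every finite continuous quotient, its order is a product of primes in $\pi$. We write $p'$ for the set of primes different from $p$. A \emph{$p$-subgroup} is a subgroup, closed or not, which consists of $p$-elements. The intersection of the Sylow $p$-subgroups is denoted by $O_p(G)$. The \emph{Fitting subgroup} $\Fit(G)=\prod_p O_p(G)$ is the largest closed normal pronilpotent subgroup of $G$.

A homomorphism into a topological group $H$ is \emph{continuous modulo} a closed normal subgroup $N$ if its composite with $H\to H/N$ is continuous.
\end{definition}

We use profinite Sylow theory as in \cite[Section 2.3]{RZ}. Every closed pro-$p$ subgroup lies in a Sylow $p$-subgroup, any two Sylow $p$-subgroups are conjugate, and a Sylow $p$-subgroup meets a closed normal subgroup $V$ in a Sylow $p$-subgroup of $V$. The procyclic group $\overline{\langle g\rangle}$ is the product of its Sylow subgroups. This gives a factorization $g=g_pg_{p'}$ into a $p$-element and a $p'$-element which commute and lie in $\overline{\langle g\rangle}$. A factorization into a commuting $p$-element and $p'$-element is unique, because it is unique in finite groups.

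The description of $\pi$-elements by roots in the next proposition is well known.

\begin{proposition}\label{prop_algebraic}
Let $\alpha: G\to H$ be a homomorphism of profinite groups.
\begin{enumerate}
\item An element of $G$ is a $\pi$-element if and only if it is an $n$-th power for every $n\geq 1$ without prime factors in $\pi$.
\item The Sylow $p$-subgroups of $G$ are exactly its maximal $p$-subgroups.
\item We have $\alpha(g_p)=\alpha(g)_p$ and $\alpha(g_{p'})=\alpha(g)_{p'}$ for all $g\in G$. Every Sylow $p$-subgroup $R$ of $G$ is mapped into a Sylow $p$-subgroup $P$ of $H$, and $R=\alpha^{-1}(P)$ if $\alpha$ is injective.
\item An isomorphism maps Sylow subgroups onto Sylow subgroups, and $\Fit(G)$ onto $\Fit(H)$.
\end{enumerate}
\end{proposition}

\begin{proof} \hfill
\begin{enumerate}
\item If $g$ is a $\pi$-element, then $\overline{\langle g\rangle}$ is a quotient of $\prod_{p\in\pi}\ZZ_p$, where every element has the required roots. Conversely, let $Q$ be a finite continuous quotient, and let $n$ be the largest divisor of $|Q|$ without prime factors in $\pi$. Every $n$-th power in $Q$ is a $\pi$-element.
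\item The set of $p$-elements is closed. So the closure of a $p$-subgroup is a $p$-subgroup, hence a pro-$p$ group, and it lies in a Sylow $p$-subgroup.
\item By (1), $\alpha$ maps $\pi$-elements to $\pi$-elements. The two formulas follow from the uniqueness of the factorization, and $P$ exists by (2). Suppose that $\alpha$ is injective and $\alpha(g)\in P$. Then $\alpha(g_{p'})=\alpha(g)_{p'}=1$, so $g$ is a $p$-element. Thus $\alpha^{-1}(P)$ is a $p$-subgroup containing $R$, and it equals $R$ by (2).
\item The first assertion follows from (1) and (2). Hence $\alpha(O_p(G))=O_p(H)$. Now use (3) and the fact that $g\in\Fit(G)$ if and only if $g_p\in O_p(G)$ for all $p$. \qedhere
\end{enumerate}
\end{proof}

Continuity can be tested on Sylow subgroups.

\begin{proposition}\label{prop_test}
Let $\psi: G\to Q$ be a homomorphism from a profinite group to a finite group. Suppose that for every prime $p$ it is continuous on some Sylow $p$-subgroup $R_p$ of $G$. Then $\psi$ is continuous.
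\end{proposition}

\begin{proof}
Choose an open normal subgroup $N$ of $G$ with $\psi(R_p\cap N)=1$ for the finitely many primes $p$ dividing $|Q|$. Let $g\in N$, and let $p$ be such a prime. Then $g_p\in N$, and $g_p$ is conjugate to an element of $R_p$. This element lies in $R_p\cap N$, because $N$ is normal. Hence $\psi(g)_p=\psi(g_p)=1$. As this holds for every $p$ dividing $|Q|$, we get $\psi(g)=1$.
\end{proof}

\section{Isomorphisms of Profinite Groups}

The following lemma recovers the topology of a Sylow subgroup from its intersections with the other ones.

\begin{lemma}\label{lem_intersect}
Let $P$ be a Sylow $p$-subgroup of a profinite group $H$, and let $U$ be an open subgroup containing $O_p(H)$. Then there are finitely many Sylow $p$-subgroups $P_1,\dots,P_r$ of $H$ such that
\[
D=P\cap P_1\cap\dots\cap P_r
\]
is open in $P$ and contained in $U$.
\end{lemma}

\begin{proof}
Let $\mathcal S$ be the set of Sylow $p$-subgroups $Q$ of $H$ for which $P\cap Q$ is open in $P$.
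\begin{enumerate}
\item Let $h\in H$ and let $V$ be an open normal subgroup. We claim that some $Q\in\mathcal S$ is contained in $P^hV$. The group $P\cap V$ is a Sylow subgroup of $V$, and all its conjugates in $H$ are conjugate to it in $V$. So $H=N_H(P\cap V)\,V$; this is the Frattini argument. Write $h=nv$ with $n\in N_H(P\cap V)$ and $v\in V$, and put $Q=P^n$. Then $Q\supseteq (P\cap V)^n=P\cap V$, so $Q\in\mathcal S$. Moreover $QV=P^hV$.
\item Since every $P^h$ is closed, it follows that
\[
\bigcap_{Q\in\mathcal S}Q\subseteq\bigcap_{h}\bigcap_{V}P^hV=\bigcap_h P^h=O_p(H)\subseteq U.
\]
The compact sets $Q\setminus U$, $Q\in\mathcal S$, therefore have empty intersection. Finitely many of them already have empty intersection, and this gives $P_1,\dots,P_r$. \qedhere
\end{enumerate}
\end{proof}

\begin{theorem}\label{thm_profinite}
Every isomorphism $\alpha: G\to H$ of profinite groups induces an isomorphism of topological groups $G/\Fit(G)\to H/\Fit(H)$.
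\end{theorem}

We deduce this from a statement about more general homomorphisms.

\begin{theorem}\label{thm_general}
A homomorphism $\alpha: G\to H$ of profinite groups is continuous modulo $\Fit(H)$ in each of the following cases:
\begin{enumerate}
\item[(a)] The preimage of every Sylow subgroup of $H$ is closed in $G$.
\item[(b)] The map $\alpha$ is injective and $\alpha(G)$ is normal in $H$.
\end{enumerate}
\end{theorem}

\begin{proof}
For a prime $p$, let $R$ be a Sylow $p$-subgroup of $G$, and let $P$ be a Sylow $p$-subgroup of $H$ containing $\alpha(R)$.
\begin{enumerate}
\item Condition (b) implies (a). By proposition \ref{prop_algebraic} we have $R=\alpha^{-1}(P)$. Every Sylow $p$-subgroup of $H$ has the form $P^h$. Since $\alpha(G)$ is normal, $\theta(g)=\alpha^{-1}(\alpha(g)^h)$ defines an automorphism of $G$, and $\alpha^{-1}(P^h)=\theta(R)$. By the same proposition $\theta(R)$ is a Sylow subgroup of $G$, so it is closed.
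\item Assume (a), and let $U$ be an open normal subgroup of $H$ containing $\Fit(H)$. Take $D$ as in lemma \ref{lem_intersect}. The group $R\cap\alpha^{-1}(D)$ is closed, because $D$ is an intersection of Sylow subgroups. Its index in $R$ is at most $[P:D]$. It is therefore open in $R$, and $\alpha$ maps it into $U$. So $G\to H/U$ is continuous on $R$.
\item The prime $p$ was arbitrary, so $G\to H/U$ is continuous by proposition \ref{prop_test}. The group $H/\Fit(H)$ is the inverse limit of these quotients $H/U$. \qedhere
\end{enumerate}
\end{proof}

\begin{proof}[Proof of theorem \ref{thm_profinite}]
By proposition \ref{prop_algebraic}, $\alpha$ induces a bijection $G/\Fit(G)\to H/\Fit(H)$. It is continuous by theorem \ref{thm_general}(b), and both groups are compact.
\end{proof}

The next two examples show that the hypotheses and the conclusion cannot be improved in general. Both use the standard device of limits along an ultrafilter. We fix a non-principal ultrafilter $\mathcal U$ on $\NN$.

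\begin{example}[the Fitting subgroup is needed]\label{ex_freeprop}
Let $G$ be the free pro-$p$ group on an infinite basis converging to $1$, and let $x_0,x_1,x_2,\dots$ be distinct basis elements. For $n\geq1$, let $\varphi_n$ be the continuous endomorphism which sends $x_n$ to $x_nx_0$ and fixes the rest of the basis. Then
\[
\varphi(g)=\lim_{n\to\mathcal U}\varphi_n(g)
\]
is an endomorphism of $G$. We show that it is bijective and discontinuous.
\begin{enumerate}
\item Put $G_1=G$, and let $G_2$ be the closed subgroup generated by $x_0$ and $[G,G]$. For $k\geq3$, let $G_k$ be the closed subgroup generated by all $[G_i,G_j]$ with $i+j=k$. These subgroups are normal, and $[G_i,G_j]\subseteq G_{i+j}$ for all $i,j$. By induction they decrease, and $G_k$ lies in the $\lceil k/2\rceil$-th term of the closed lower central series. So $\bigcap_kG_k=1$, and $G=\varprojlim G/G_k$ by compactness.
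\item We claim that $\varphi_n(g)\in gG_{k+1}$ for all $g\in G_k$. It suffices to check this on topological generators of $G_k$. For $k=1$ it holds on the basis, since $x_0\in G_2$. For $k\geq 2$ the generators are commutators $[a,b]$ with $a\in G_i$, $b\in G_j$ and $i+j=k$, together with the fixed element $x_0$ if $k=2$. By induction $\varphi_n([a,b])=[aa',bb']$ with $a'\in G_{i+1}$ and $b'\in G_{j+1}$. This is congruent to $[a,b]$ modulo $G_{k+1}$.
\item The cosets of $G_{k+1}$ are closed, so $\varphi$ has the same property. Thus $\varphi$ preserves the series and induces the identity on each $G_k/G_{k+1}$. It is then bijective on each $G/G_k$, and hence on $G$.
\item The products $y_m=x_mx_{m+1}x_{m+2}\cdots$ converge, and $y_m\to1$. For $n\geq m\geq1$ we have $\varphi_n(y_m)=x_m\cdots x_n\,x_0\,y_{n+1}$. Letting $n\to\infty$ gives $\varphi(y_m)=y_mx_0$, and so $\varphi(y_m)\to x_0$.
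\end{enumerate}
The automorphism $\varphi$ is therefore discontinuous modulo every closed normal subgroup which does not contain $x_0$. Since $x_0$ can be any basis element, $\Fit(G)=G$ is the only closed normal subgroup modulo which all automorphisms of $G$ are continuous. Note that $G$ has no nontrivial solvable normal subgroup (see \cite[Chapter 8]{RZ}).
\end{example}

\begin{example}[injectivity and normality are needed]
Let $G=A_5^{\NN}$ and $\psi(g)=\lim_{n\to\mathcal U}g_n$. Then $\psi: G\to A_5$ is a discontinuous epimorphism. The map $g\mapsto(g,\psi(g))$ is a discontinuous embedding of $G$ as a subgroup of finite index in $G\times A_5$. Both targets have trivial Fitting subgroup. So, unlike Johnson's theorem, ours does not extend to epimorphisms.
\end{example}

To compute Fitting subgroups we use the fact that normal subgroups of coprime orders in a finite group commute. In any finite continuous quotient of $H$, the image of $O_p(H)$ therefore centralizes every normal subgroup of order prime to $p$.

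\begin{examples}[for theorem \ref{thm_profinite}] The following groups have a unique profinite topology.
\begin{enumerate}
\item Profinite groups without abelian composition factors, since their Fitting subgroup is trivial.
\item Free pro-$\mathcal C$ groups $H$ of infinite rank, where $\mathcal C$ is closed under subgroups, quotients and extensions, and contains groups of two different prime orders. This includes the free profinite and the free prosolvable groups. Let $p$ be a prime and $H\to Q$ a finite continuous quotient, and choose a prime $\ell\neq p$ with $\ZZ/\ell\in\mathcal C$. Some basis element has trivial image in $Q$. Send it to the unit of the group ring $\FF_\ell[Q]$, and send the other basis elements to their images in $Q$. This defines a continuous epimorphism onto $\FF_\ell[Q]\rtimes Q$, in which $\FF_\ell[Q]$ is its own centralizer. So $O_p(H)$ has trivial image in $Q$, and $\Fit(H)=1$. The only other nontrivial classes with these closure properties are the classes of finite $p$-groups, for which uniqueness fails by example \ref{ex_freeprop}.
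\item Just infinite profinite groups $H$. If $\Fit(H)\neq1$, then some $A=O_p(H)$ is open. The Frattini subgroup of $A$ is nontrivial, since otherwise $A$ would be elementary abelian and each of its elements would lie in a finite normal subgroup of $H$. So the Frattini subgroup is open, and $A$ is topologically finitely generated. By Serre's theorem, all subgroups of finite index in $A$, and hence in $H$, are open.
\end{enumerate}
\end{examples}

For a number field $K$, put $K^{(0)}=K$, and let $K^{(m+1)}$ be the maximal abelian extension of $K^{(m)}$. A field is \emph{solvably closed} if it has no nontrivial abelian extension. We use two known results.
\begin{itemize}
\item Uchida \cite{Uchida}: Let $\Omega_i/K_i$, $i=1,2$, be solvably closed Galois extensions of number fields. Every topological isomorphism $\Gal(\Omega_1/K_1)\to\Gal(\Omega_2/K_2)$ is conjugation by a unique field isomorphism $\Omega_1\to\Omega_2$.
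\item Sa\"{\i}di and Tamagawa \cite{ST}: Two number fields $K$ and $L$ are isomorphic if $\Gal(K^{(3)}/K)$ and $\Gal(L^{(3)}/L)$ are isomorphic as profinite groups.
\end{itemize}

\begin{corollary}\label{cor_galois} Let $K$ and $L$ be number fields.
\begin{enumerate}
\item[(a)] Uchida's theorem holds for all abstract isomorphisms. In particular, every abstract automorphism of the Galois group of the maximal solvable extension of $\QQ$ is inner.
\item[(b)] For $m\geq1$, every abstract isomorphism $\Gal(K^{(m+1)}/K)\to\Gal(L^{(m+1)}/L)$ induces a topological isomorphism $\Gal(K^{(m)}/K)\to\Gal(L^{(m)}/L)$.
\item[(c)] If $\Gal(K^{(4)}/K)$ and $\Gal(L^{(4)}/L)$ are isomorphic as abstract groups, then $K\cong L$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $\Omega'\subseteq\Omega$ be Galois extensions of $K$. Suppose that $\Omega'$ contains all roots of unity and that $\Omega$ contains all abelian extensions of $\Omega'$. We show that $\Fit(H)\subseteq\Gal(\Omega/\Omega')$, where $H=\Gal(\Omega/K)$.
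\begin{enumerate}
\item Fix primes $\ell\neq p$ and a finite Galois extension $E/K$ inside $\Omega'$ which contains the $\ell$-th roots of unity. Put $\Gamma=\Gal(E/K)$. Take a prime $\mathfrak P$ of $E$ above a prime of $K$ which splits completely. Choose $a\in E$ with valuation $1$ at $\mathfrak P$ and valuation $0$ at the other conjugates of $\mathfrak P$. Comparing valuations shows that the elements $\sigma(a)$, $\sigma\in\Gamma$, are linearly independent in $E^*/E^{*\ell}$.
\item The field $M$ obtained from $E$ by adjoining the $\ell$-th roots of all $\sigma(a)$ is Galois over $K$ and lies in $\Omega$. By Kummer theory, $A=\Gal(M/E)$ is a direct product of groups $A_\sigma$ of order $\ell$, where $A_\sigma$ fixes the roots of $\tau(a)$ for all $\tau\neq\sigma$. Conjugation by $\Gal(M/K)$ permutes these factors through the regular action of $\Gamma$. So $A$ is its own centralizer in $\Gal(M/K)$.
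\item The image of $O_p(H)$ in $\Gal(M/K)$ centralizes $A$, so $O_p(H)$ fixes $E$ pointwise. The fields $E$ exhaust $\Omega'$, and the inclusion follows.
\end{enumerate}
If $\Omega$ is solvably closed we may take $\Omega'=\Omega$, and so $\Fit(H)=1$. For $\Omega=K^{(m+1)}$ and $\Omega'=K^{(m)}$, the normal subgroup $\Gal(\Omega/\Omega')$ is abelian, so it equals $\Fit(H)$. Theorem \ref{thm_profinite} now gives (a) and (b). Part (c) follows from (b) and \cite{ST}.
\end{proof}

\section{Isomorphisms beyond Profinite Groups}

We first keep the target profinite and allow other topologies on the source. In the Polish case we follow the usual method of exhibiting open subgroups as analytic sets, as in \cite{GP}.

\begin{theorem}\label{thm_other}
Let $\alpha: G\to H$ be an isomorphism from a topological group onto a profinite group. Then $\alpha$ is continuous modulo $\Fit(H)$ in each of the following cases:
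\begin{enumerate}
\item[(a)] $G$ is locally compact.
\item[(b)] $G$ is Polish and $H$ is second countable.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of \textup{(a)}]
By the solution of Hilbert's fifth problem \cite{MZ}, a nontrivial connected locally compact group contains a nontrivial one-parameter subgroup. A profinite group has no nontrivial divisible subgroup. So $G$ is totally disconnected and has an open profinite subgroup $C$.

Fix $p$. By proposition \ref{prop_algebraic} there is a Sylow $p$-subgroup $P$ of $H$ such that $C\cap\alpha^{-1}(P)$ is a Sylow subgroup of $C$. The subgroup $\alpha^{-1}(P)$ thus meets an open subgroup in a closed set, so it is closed in $G$. Since $\alpha$ is onto, the preimages of the other Sylow $p$-subgroups are its conjugates, and they are closed too. Apply theorem \ref{thm_general}(a) to $\alpha|_C$.
\end{proof}

\begin{proof}[Proof of \textup{(b)}]
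Identify $G$ with $H$ through $\alpha$. The word ``analytic'' refers to the Polish topology of $G$, and all other notions refer to $H$. Analytic sets are stable under countable unions, countable intersections, finite products, and continuous images and preimages \cite[Section 14]{Kechris}. Let $U\supseteq\Fit(H)$ be an open normal subgroup of $H$.
\begin{enumerate}
\item The set $T_\pi$ of $\pi$-elements is analytic by proposition \ref{prop_algebraic}(1).
\item Every Sylow $p$-subgroup $P$ is analytic. Let $x_1,x_2,\dots$ be dense in $P$. If $\langle g,x_1,x_2,\dots\rangle\subseteq T_p$, then the closure of this group is a $p$-subgroup containing $P$, and so $g\in P$. Hence $g\in P$ if and only if $w(g,x_1,x_2,\dots)\in T_p$ for each of the countably many group words $w$.
\item By lemma \ref{lem_intersect}, $P\cap U$ is a finite union of cosets of a finite intersection of Sylow subgroups, so it is analytic. The union of its conjugates is $T_p\cap U$, which is therefore analytic as well.
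\item An element $g$ lies in $U$ if and only if $g_p\in U$ for each prime $p$ dividing $[H:U]$. The condition $g_p\in U$ says that $g=ab=ba$ for some $a\in T_p\cap U$ and $b\in T_{p'}$. So $U$ is analytic, and it has the Baire property in $G$. Having finite index, it is not meagre. By Pettis' theorem \cite[9.9]{Kechris} it is open in $G$. \qedhere
\end{enumerate}
\end{proof}

If $\Fit(H)=1$, the open mapping theorem now shows that $H$ has only one $\sigma$-compact locally compact group topology. If $H$ is also second countable, it has only one Polish group topology.

We turn to arbitrary compact groups. The following notion is the group version of Rickart's separating ideal \cite{Rickart}.

\begin{definition}
The \emph{separating subgroup} of an isomorphism $\alpha: G\to H$ of compact groups is $S(\alpha)=\bigcap_V\overline{\alpha(V)}$, where $V$ runs through the identity neighbourhoods of $G$.
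\end{definition}

\begin{lemma}\label{lem_separating}
The set $S(\alpha)$ is a closed normal subgroup of $H$. The map $\alpha$ is continuous modulo a closed normal subgroup $N$ if and only if $S(\alpha)\subseteq N$.
\end{lemma}

\begin{proof}
The closure of the graph of $\alpha$ is a subgroup of $G\times H$ which projects onto $H$, and $S(\alpha)$ consists of those $s$ for which it contains $(1,s)$. This proves the first assertion. Continuity modulo $N$ clearly implies $S(\alpha)\subseteq N$. Conversely, by compactness every open set containing $S(\alpha)$ contains some $\overline{\alpha(V)}$. Apply this to the preimages of the open identity neighbourhoods of $H/N$.
\end{proof}

Write $G_0$ for the identity component of a compact group $G$. We need the following classical facts; see \cite[Chapter 9]{HM} and \cite{vdW}.
\begin{itemize}
\item The group $G_0$ is divisible. As $G/G_0$ is profinite, $G_0$ is the largest divisible subgroup of $G$.
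\item We have $G_0=Z(G_0)_0\,[G_0,G_0]$, and $G_0/Z(G_0)$ is a direct product of compact connected simple Lie groups with trivial centre.
\item Such Lie groups are simple as abstract groups, and all isomorphisms between them are continuous.
\end{itemize}

\begin{theorem}\label{thm_compact}
Let $\alpha: G\to H$ be an isomorphism of compact groups. Then $S=S(\alpha)$ is pronilpotent and centralizes $H_0$, and $\alpha$ induces an isomorphism of topological groups $G/\alpha^{-1}(S)\to H/S$.
\end{theorem}

\begin{proof}
The last assertion follows from lemma \ref{lem_separating} and compactness. By the first fact above, $\alpha(G_0)=H_0$, and hence $\alpha(Z(G_0))=Z(H_0)$.
\begin{enumerate}
\item The image of $S$ in $H/H_0$ lies in $\Fit(H/H_0)$. This follows from lemma \ref{lem_separating} and from theorem \ref{thm_profinite}, applied to the induced isomorphism $G/G_0\to H/H_0$.

\item The group $S$ centralizes $[H_0,H_0]$. Let $\beta: G/Z(G_0)\to H/Z(H_0)$ be the induced isomorphism. A nontrivial normal subgroup of $G_0/Z(G_0)$ contains one of the simple factors, as one sees by taking commutators with a factor onto which it projects nontrivially. So the simple factors are exactly the minimal normal subgroups. Hence $\beta$ maps each simple factor $L$ of $G_0/Z(G_0)$ onto a simple factor of $H_0/Z(H_0)$, and $\beta|_L$ is continuous.

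Let $s$ be the image of an element of $S$ in $H/Z(H_0)$. Choose a net $g_i\to1$ in $G/Z(G_0)$ with $\beta(g_i)\to s$, and let $1\neq x\in L$. The elements $x^{g_i}$ converge to $x$, and each of them lies in some simple factor. So they eventually lie in $L$, and
\[
\beta(x)^s=\lim_i\beta(x^{g_i})=\beta(x).
\]
The simple factors generate a dense subgroup, so $s$ centralizes $H_0/Z(H_0)$. Conjugation by an element of $S$ thus changes each element of $H_0$ only by a central factor, and it fixes all commutators.

\item The group $S$ centralizes every $y\in H$ whose centralizer is open. Indeed, $\alpha^{-1}(C_H(y))$ is the centralizer of $\alpha^{-1}(y)$, so it is closed. It has finite index, so it is open. The definition of $S$ gives $S\subseteq C_H(y)$.

\item The group $S$ centralizes $Z=Z(H_0)_0$. By step (3) it suffices to show that the subgroup of elements of $Z$ with open centralizer in $H$ is dense in $Z$. The character group $A$ of $Z$ is torsion-free, and $H$ acts on it with open stabilizers. So $A\otimes\QQ$ is a union of finite-dimensional representations of finite continuous quotients of $H$. By Maschke's theorem it is a direct sum of such representations $W_j$.

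Let $0\neq\chi\in A$, and choose $j$ such that the component $\chi_j\in W_j$ is nonzero. Take a $\QQ$-linear map $\lambda: W_j\to\RR$ with $\lambda(\chi_j)\notin\ZZ$. By Pontryagin duality, the composite $A\to W_j\to\RR\to\RR/\ZZ$ is an element $y\in Z$. The character $\chi$ is nontrivial on $y$, and $y$ is fixed by the open subgroup of $H$ which acts trivially on $W_j$. No nontrivial character therefore vanishes on our subgroup, and it is dense.

\item By steps (2) and (4), $S$ centralizes $H_0$. So $S\cap H_0$ is central in $S$, and $S/(S\cap H_0)$ is a pronilpotent profinite group by step (1). Every Lie quotient of $S$ is then a central extension of a finite nilpotent group, and hence nilpotent. \qedhere
\end{enumerate}
\end{proof}

\section{Open questions}

\subsection{Pro-$p$ Galois groups}
Theorem \ref{thm_profinite} gives no information on pro-$p$ groups, where both behaviours occur: topologically finitely generated groups have a unique profinite topology, and free groups of infinite rank do not. The automorphisms in example \ref{ex_freeprop} depend on the absence of relations.

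\begin{question}
Does the Galois group of the maximal pro-$p$ extension of a number field have a discontinuous automorphism?
\end{question}

\subsection{The number of solvable steps}
Corollary \ref{cor_galois}(c) uses one step more than the theorem of Sa\"{\i}di and Tamagawa, because the last step is the Fitting subgroup.

\begin{question}
Is a number field $K$ determined by the abstract group $\Gal(K^{(3)}/K)$?
\end{question}

\end{document}
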